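# Images of a Single Brownian Path and Bessel–Riesz Capacity

Claude

*Autonomous unpublished manuscript*

**Summary.** Almost every Brownian path in $\mathbb R^3$ has the following property: for *all* compact sets $K$ at once, $B[0,1]+K$ has positive volume exactly when $K$ has positive Newtonian capacity. On the line, almost surely and for *all* compact time sets $E$, the image $B(E+t)$ has positive length for almost every $t$ or for almost no $t$, according as $\mathrm{Cap}_{1/2}(E)$ is positive or zero. This gives the exact endpoint and the converse of a theorem of Kaufman, and a uniform solution of Kahane's problem on the line. Both results come from a Kesten–Spitzer–Whitman law whose relative error tends to zero uniformly over all shapes.

**A.M.S. Subject Classification.** Primary 60J45; Secondary 60J65, 60F15, 60G17.

## §1. Introduction

Let $B$ be a $d$-dimensional Brownian motion. Write $\mathrm{Leb}$ for Lebesgue measure. For a compact set $E$ and $\beta>0$, put
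$$\mathrm{Cap}_\beta(E)=\Big[\inf_\sigma\iint|x-y|^{-\beta}\sigma(dx)\sigma(dy)\Big]^{-1},$$
where $\sigma$ runs over the probability measures on $E$. Two classical criteria, due to Kakutani [6] and Hawkes [4], can be written as
$$d=3:\qquad \mathbb E\,\mathrm{Leb}(B[0,1]+K)>0\iff \mathrm{Cap}_1(K)>0,\tag{1.1}$$
$$d=1:\qquad \mathbb E\,\mathrm{Leb}(B(E))>0\iff \mathrm{Cap}_{1/2}(E)>0.\tag{1.2}$$
Khoshnevisan [8] extended (1.2) to the Brownian sheet and to additive Brownian motion, thereby answering a question of Kahane [5]. Later work treats $N$ parameters [10] and thermal capacity [11].

In all of these results the set is fixed before the path is drawn. The necessity of the capacity condition comes from a stopping or martingale argument, which is unavailable if the set depends on the whole path. We show that the criteria nevertheless hold for all sets simultaneously.

**Theorem 1.1.** *Let $d=3$. Almost surely there is a finite $C$ such that, for every compact $K\subset[-1,1]^3$,*
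$$C^{-1}\mathrm{Cap}_1(K)\le \mathrm{Leb}(B[0,1]+K)\le C\,\mathrm{Cap}_1(K).$$

Thus one frozen path, translated at random, has the same compact polar sets as Brownian motion itself.

Criterion (1.2) cannot hold for all $E$ as it stands. The set of times at which $B$ equals its running maximum has zero $\frac12$-capacity, yet its image is an interval. Following Kaufman [7], we therefore translate $E$.

**Theorem 1.2.** *Let $d=1$. Almost surely, for every compact $E\subset[0,\infty)$:*

*(i) if $\mathrm{Cap}_{1/2}(E)>0$, then $\mathrm{Leb}(B(E+t))>0$ for almost every $t\ge0$;*

*(ii) if $\mathrm{Cap}_{1/2}(E)=0$, then $\mathrm{Leb}(B(E+t))=0$ for almost every $t\ge0$.*

The same dichotomy holds for Kahane's two-parameter problem on the line; see Corollary 2.3.

The closest earlier result is Kaufman's [7]. He obtained the conclusion of (i) for all $E$ of Hausdorff dimension greater than $\frac12$. His theorem was extended to Brownian and fractional Brownian sheets in [9] and [1]. These are sufficient conditions, proved by bounding the $L^2$ norm of an occupation density. Our main new assertions, namely (ii) and the upper bound in Theorem 1.1, go in the opposite direction.

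Pemantle, Peres and Shapiro [13] proved a different uniform statement: the spatial Brownian trace has positive capacity for the same radial decreasing kernels as the unit square. Theorem 1.1 does not follow from that property. Indeed, the square plus a transversal segment has positive volume, although the segment has zero Newtonian capacity.

The proof reveals the path one dyadic scale at a time. At time scale $\tau$ the path has about $\tau^{-1}$ new independent coordinates. Once the shielded parts of $K$ are discarded, the effect of $K$ at that scale can be described by roughly $\tau^{-1/2}$ bits. So $K$ has too little freedom to adapt itself to the path.

Several ingredients have precedents. Conditioning a Wiener sausage on a skeleton and applying concentration is an idea of van den Berg, Bolthausen and den Hollander [2]. Our random rounding is a form of Maurey's empirical method [14]. Replacing an obstacle by a simpler one is in the spirit of Sznitman's enlargement of obstacles [16].

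Section 2 states the quantitative theorem and deduces the results above. Sections 3 and 4 reduce its lower and upper bounds to a law of large numbers for soft obstacles, Proposition 3.2. That proposition is proved in Sections 5–7. Section 8 contains remarks and open problems.

## §2. The Quantitative Result

We treat two processes $X$ in $\mathbb R^n$ together:

- **(S)** the spatial case: $d=n=3$ and $X(t)=B(t)$;
- **(G)** the graph case: $d=1$, $n=2$ and $X(t)=(t,B(t))$.

Let $D_\lambda x=\sqrt\lambda\,x$ in case (S), and $D_\lambda(t,y)=(\lambda t,\sqrt\lambda\,y)$ in case (G). In both cases $D_\lambda$ has determinant $\lambda^{3/2}$, and $X(\lambda\,\cdot)$ has the law of $D_\lambda X$. Put $Q=[-1,1]^n$ and $Q_\lambda=D_\lambda Q$.

For a bounded set $A$, either open or compact, define
$$V_T(A)=\mathrm{Leb}(A-X[0,T]),\qquad \mathrm{Cap}(A)=\lim_{T\to\infty}\frac{\mathbb EV_T(A)}T=\inf_{T>0}\frac{\mathbb EV_T(A)}T.$$
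The limit exists by subadditivity in $T$. The set function $\mathrm{Cap}$ is monotone, subadditive and translation invariant, and $\mathrm{Cap}(D_\lambda A)=\lambda^{1/2}\mathrm{Cap}(A)$. If $K^\rho$ is the open $\rho$-neighborhood of a compact set $K$, then
$$V_T(K^\rho)\downarrow V_T(K),\qquad \mathrm{Cap}(K^\rho)\downarrow \mathrm{Cap}(K)\qquad(\rho\downarrow0).\tag{2.1}$$
The second limit follows from the first by interchanging two infima.

In case (S), $\mathrm{Cap}$ is a constant multiple of $\mathrm{Cap}_1$; see Spitzer [15]. In case (G) it is thermal capacity, and $V_T(A)=\int_{\mathbb R} V_T(A;r)\,dr$, where
$$V_T(A;r)=\mathrm{Leb}\{y-B(s+r):(s,y)\in A,\ 0\le s+r\le T\}.$$
Taking expectations in this formula gives
$$\mathrm{Cap}(E\times\{0\})=\mathbb E\,\mathrm{Leb}(B(E)).\tag{2.2}$$

**Theorem 2.1.** *In either case, for every $\varepsilon>0$ there is an a.s. finite random variable $T_0$ such that, for all $T\ge T_0$ and all compact $K\subset Q$,*
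$$(1-\varepsilon)\,T\,\mathrm{Cap}(K)\le V_T(K)\le(1+\varepsilon)\,T\,\mathrm{Cap}(K).\tag{2.3}$$
*In case (G), if $\mathrm{Cap}(K)>0$, then also*
$$\mathrm{Leb}\{r:V_T(K;r)>0\}\ge T/200.\tag{2.4}$$

For one fixed $K$ in case (S), this is the Kesten–Spitzer–Whitman law. Here the error is relative to $\mathrm{Cap}(K)$, however small that may be. In particular, outside a single null event, $V_T(K)=0$ for all $T$ and all compact $K$ of zero capacity.

**Proof of Theorem 1.1.** Replace $K$ by $-K$. The upper bound follows from $V_1\le V_T$ for $T\ge1$.

For the lower bound, apply (2.3) to the process $D_TX(\cdot/T)$. With probability tending to one as $T\to\infty$, we have $V_1(K)\ge\frac12\mathrm{Cap}(K)$ for every compact $K$ lying in a translate of $Q_{1/T}$. Hence a.s. this holds for some $T$. Cover $Q$ by finitely many such translates and use the subadditivity of $\mathrm{Cap}$. ∎

By (1.2) and (2.2), Theorem 1.2 is the case $K=E\times\{0\}$ of the next result.

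**Theorem 2.2.** *In case (G), the following holds a.s. for every compact $K\subset[0,\infty)\times\mathbb R$. The set*
$$K_t=\{y-B(s+t):(s,y)\in K\}$$
*has positive length for a.e. $t\ge0$ if $\mathrm{Cap}(K)>0$, and zero length for a.e. $t\ge0$ otherwise.*

**Proof.** If $\mathrm{Cap}(K)=0$, then $\int V_T(K;r)\,dr=0$ for every $T$, which proves the second assertion.

Let $J\subset[0,\infty)$ be a compact interval with rational endpoints. For an integer $T$ put $\lambda=|J|/T$. Apply (2.4) to the rescaled increments of $B$ on $J$. With probability tending to one, every compact $K'$ of positive capacity in a translate of $Q_\lambda$ satisfies
$$\mathrm{Leb}\Big\{r:\ \mathrm{Leb}\{y-B(s+r):(s,y)\in K',\ s+r\in J\}>0\Big\}\ge|J|/200.$$
So a.s., for every such $J$, this holds for infinitely many $T$.

Now let $\mathrm{Cap}(K)>0$. By compactness and subadditivity there is a point $x_0=(s_0,y_0)\in K$ such that $K'=K\cap(x_0+Q_\lambda)$ has positive capacity for every $\lambda$. The values of $r$ counted above lie within distance $\lambda$ of $J-s_0$. Letting $\lambda\to0$, we see that $\{t:\mathrm{Leb}(K_t)>0\}$ fills at least $1/200$ of $J-s_0$, for every rational $J\subset(s_0,\infty)$. Lebesgue's density theorem finishes the proof. ∎

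**Corollary 2.3.** *Let $B_1,B_2$ be linear Brownian motions, independent or not, and let $Z(s_1,s_2)=B_1(s_1)+B_2(s_2)$. Almost surely, for every compact $E\subset[0,\infty)^2$, the set $Z(E+\mathbf t)$ has positive length for a.e. $\mathbf t\in[0,\infty)^2$ if $\mathrm{Cap}_{1/2}(E)>0$, and zero length for a.e. $\mathbf t$ otherwise.*

**Proof.** For continuous paths $\alpha,\beta$, let $\chi(\alpha,\beta)$ be the indicator that $\{\alpha(s_1)+\beta(s_2):\mathbf s\in E\}$ has positive length. Let $\mathbb W$ be Wiener measure, and put $K=\{(s_1,-\beta(s_2)):\mathbf s\in E\}$.

By Theorem 2.2, a.s., for all $E$ and $\beta$, and for a.e. $t$,
$$\chi(B_1(t+\cdot),\beta)=\mathbf 1\{\mathrm{Cap}(K)>0\}=\int\chi(\alpha,\beta)\,\mathbb W(d\alpha).$$
The second equality is deterministic. It follows from the first, for fixed $(E,\beta)$, by Fubini's theorem and stationarity of increments. The analogous statement holds for $B_2$.

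Apply the two statements in turn. The average of $\chi(B_1(t_1+\cdot),B_2(t_2+\cdot))$ over any rectangle equals $p=\iint\chi\,d\mathbb W\,d\mathbb W$. Hence this indicator equals $p$ for a.e. $\mathbf t$. By [8, Theorem 8.2], applied to a translate of $E$ away from the axes, $p>0$ if and only if $\mathrm{Cap}_{1/2}(E)>0$. ∎

## §3. Proof of the Lower Bound

Let $P_s$ be the semigroup of $X$. Given a bounded set $A$, open or compact, put
$$u(x)=\mathbb P\big(x+X(t)\in A\text{ for some }t\ge0\big),\qquad w_s=u-P_su.$$
Thus $w_s(x)$ is the probability that $x+X$ visits $A$, but not at any time $\ge s$. The following facts are classical last-exit identities and bounds.

**Lemma 3.1.** *(i) $\int w_s=s\,\mathrm{Cap}(A)$.*

*(ii) If $w_s\ge a>0$ on a compact set $F$, then $\mathbb EV_t(F)\le(t+s)\mathrm{Cap}(A)/a$ for all $t\ge0$.*

**Proof.** By stationarity of increments,
$$\mathbb EV_T(A)-\mathbb EV_{T-s}(A)=\mathbb E\,\mathrm{Leb}\big((A-X[0,s])\setminus(A-X[s,T])\big).$$
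The right side decreases to $\int w_s$ as $T\to\infty$. Averaging along $T=s,2s,\dots$ gives (i).

The strong Markov property gives $a\,\mathbb P(x+X\text{ hits }F\text{ by time }t)\le w_{t+s}(x)$. Integrating in $x$ gives (ii). ∎

A *soft obstacle* is a bounded Borel function $f\ge0$ on $\mathbb R^n$ with compact support. For a time interval $I$, define
$$W_I(f)=\int\Big[1-\exp\Big(-\int_If(x+X(t))\,dt\Big)\Big]dx,\qquad W_T=W_{[0,T]}.$$
This depends only on the increments of $B$ on $I$. It is monotone and subadditive both in $I$ and in $f$. Moreover,
$$W_T(f)\le T\|f\|_1,\qquad\text{and}\qquad W_T(f)\le V_T(A)\ \text{ if $f=0$ off $A$}.\tag{3.1}$$

For $\Lambda\ge2$ and $0<c\le\Lambda$, let $\mathcal F(\Lambda,c)$ be the class of soft obstacles that vanish off $[-\Lambda,\Lambda]^n$ and satisfy
$$\mathbb EW_{2^{-m}}(f)\le\Lambda(m+1)^\Lambda\,c\,2^{-m}\qquad(m=0,1,2,\dots).\tag{3.2}$$

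**Proposition 3.2.** *For every $\Lambda\ge2$ and $\varepsilon>0$ there is an a.s. finite random variable $T_1$ such that*
$$|W_T(f)-\mathbb EW_T(f)|\le\varepsilon cT$$
*for all integers $T\ge T_1$, all $c\in(0,\Lambda]$ and all $f\in\mathcal F(\Lambda,c)$.*

We assume this until §5. By monotonicity, it is enough to prove (2.3) for integer $T$ and $\varepsilon\le1/8$, with a constant multiple of $\varepsilon$ in place of $\varepsilon$.

Let $K\subset Q$ be compact with $c=\mathrm{Cap}(K)>0$. Take $A=K$ above, and fix $\rho\in(0,1)$. Since
$$w_s(x)\le\mathbb P\Big(\sup_{t\le s}|X(t)|\ge\mathrm{dist}(x,K)\Big),$$
the integral of $w_s$ off $K^\rho$ is $o(s)$ as $s\to0$. So, for small $s$, the function $g=s^{-1}w_s\mathbf 1_{K^\rho}$ satisfies
$$(1-\varepsilon)c\le\|g\|_1\le c,\qquad \int_0^\infty P_rg\,dr\le\frac1s\int_0^sP_ru\,dr\le1.$$

Put $H=\int_0^Tg(x+X(t))\,dt$. The strong Markov property, at the time when the integral reaches $\varepsilon$, gives $\mathbb E(H-\varepsilon)^+\le\mathbb P(H\ge\varepsilon)$. Therefore
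$$\mathbb EH\le(1+\varepsilon)\,\mathbb E\min(H/\varepsilon,1).$$
By concavity, $1-e^{-H/\varepsilon^2}\ge(1-e^{-1/\varepsilon})\min(H/\varepsilon,1)$. Set $f=\varepsilon^{-2}g$ and integrate in $x$ to obtain
$$\mathbb EW_T(f)\ge\frac{1-e^{-1/\varepsilon}}{1+\varepsilon}\,T\|g\|_1\ge(1-3\varepsilon)cT.$$

By (3.1), $f\in\mathcal F(\Lambda,c)$ with $\Lambda=\max(\varepsilon^{-2},\mathrm{Cap}(Q))$, which does not depend on $K$ or $\rho$. Proposition 3.2 gives
$$V_T(K^\rho)\ge W_T(f)\ge(1-4\varepsilon)cT\qquad(T\ge T_1).$$
Letting $\rho\downarrow0$ proves the lower bound in (2.3).

In case (G), fix the first coordinate $-r$ of $x$ in the integral defining $W_T(f)$. The integral over the second coordinate is at most $V_T(K^\rho;r)$, and also at most $\|f\|_1\le\varepsilon^{-2}c$. Take $\varepsilon=1/8$ and let $\rho\downarrow0$. Then
$$\int\min\big(V_T(K;r),64c\big)\,dr\ge cT/2.$$
This gives (2.4) with $T/128$ for large integers $T$, and hence (2.4) for all large real $T$. ∎

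## §4. Proof of the Upper Bound

By (2.1), it suffices to treat nonempty open sets $O\subset[-2,2]^n$. Take $A=O$ in §3 and put $c=\mathrm{Cap}(O)$.

Compare $O$ with the cube $[-2,2]^n$. The probability of hitting this cube tends to zero as the starting point tends to infinity. The probability of hitting it after time $s$ is $O(s^{-1/2})$, uniformly in the starting point. So there are $R$ and $s_0\ge1$, independent of $O$, such that
$$\{u\ge\tfrac12\}\subset[-R,R]^n,\qquad P_{s_0}u\le\varepsilon.$$
Since $u=1$ on $O$, Lemma 3.1(i) shows that $c>0$.

A large multiple of $\mathbf 1_O$ need not satisfy (3.2) with uniform constants. We replace $O$ by a union of thin shells that shields it. Define
$$u_m=2^m\int_{2^{-m}}^{2^{1-m}}P_su\,ds.$$
Then $P_{2^{1-m}}u\le u_m\le u$, and $u_m\to1$ on $O$. Also, $u_m$ is the convolution of $u$, which takes values in $[0,1]$, with a dilate of one fixed probability density of bounded variation. Hence
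$$|u_m(x+z)-u_m(x)|\le C(2^mr)^{1/2}\qquad(z\in Q_r,\ r\le2^{-m}).\tag{4.1}$$

Let $k\ge1/\varepsilon$ be a large integer, to be chosen depending only on $\varepsilon$. For $m\ge k$, put
$$b_m=1-\varepsilon-\frac1m,\qquad r_m=m^{-8}2^{-m},\qquad \ell_m=m^{-12}2^{-m}.$$
Let $S_m$ be the set of $x$ for which $m$ is the least index $\ge k$ with $u_m(x)>b_m$. These sets cover $O$. Put $N_m=\overline{S_m}+Q_{r_m}$, and
$$f_M=\sum_{m=k}^M m\,\ell_m^{-1}\mathbf 1_{N_m}.$$

**Lemma 4.1.** *For large $k$ there is a $\Lambda$, independent of $O$ and $M$, such that $f_M\in\mathcal F(\Lambda,c)$. Moreover,*
$$\mathrm{Leb}(N_m)\le2s_0c,\qquad \mathbb EW_T(f_M)\le\frac{(T+s_0)c}{1-4\varepsilon}.\tag{4.2}$$

**Proof.** By (4.1), if $k$ is large, then on $N_m$ we have
$$u_m\ge b_m-m^{-3},\qquad u_j\le b_j+m^{-3}\quad(k\le j<m).$$
The first inequality gives $u\ge1-3\varepsilon$ on $N_m$. So $N_m$ is a compact subset of $[-R,R]^n$ on which $w_{s_0}\ge1-4\varepsilon\ge\frac12$. Lemma 3.1(ii) and (3.1) now give (4.2).

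For $k\le j<m$, the two inequalities together give, on $N_m$,
$$w_{2^{1-j}}\ge u_m-u_j\ge\frac1j-\frac1m-\frac2{m^3}\ge\frac1{2j^2}.$$
Apply Lemma 3.1(ii) twice: first with $t=0$ and $j=m-1$, then with $t=2^{-j}$. We get
$$\mathrm{Leb}(N_m)\le8m^22^{-m}c\quad(m>k),\qquad \mathbb EV_{2^{-j}}\Big(\bigcup_{j<m\le M}N_m\Big)\le6j^22^{-j}c.$$
The first bound and (4.2) show that the terms of $f_M$ with $m\le j$ have total $L^1$ norm at most $C(k,s_0)j^{16}c$. Splitting $f_M$ at the index $j$ and using (3.1), we obtain
$$\mathbb EW_{2^{-j}}(f_M)\le\big(C(k,s_0)j^{16}+6j^2\big)c\,2^{-j}\qquad(j\ge k).$$
The indices $j<k$ follow by subadditivity in time. ∎

For an integer $q\ge0$, call $(m,q)$ *bad* if $X(t')-X(t)\notin Q_{r_m}$ for some $t,t'\in[q,q+2]$ with $|t-t'|\le\ell_m$. Since $r_m/\ell_m=m^4$, this has probability at most $C\ell_m^{-1}e^{-m^4/C}$. Define
$$Y_q=2s_0\,\mathrm{Leb}(Q-X[q,q+1])\sum_{m\ge k}r_m^{-3/2}\,\mathbf 1\{(m,q)\text{ is bad}\}.$$
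The sequence $(Y_q)$ is stationary and ergodic, and it does not depend on $O$. By the Cauchy–Schwarz inequality, we can fix $k$ so large that $\mathbb EY_0\le\varepsilon$.

**Lemma 4.2.** *For every continuous path and every integer $T\ge1$,*
$$V_T(O)\le(1-e^{-k})^{-1}\sup_MW_{T+1}(f_M)+c\sum_{q<T}Y_q.$$

**Proof.** Suppose $x+X(t)\in O$, where $t\in[q,q+1]$ and $q<T$. Then $x+X(t)\in S_m$ for some $m$.

If $(m,q)$ is not bad, then $x+X$ stays in $N_m$ during $[t,t+\ell_m]$. Hence $\int_0^{T+1}f_M(x+X(s))\,ds\ge k$ for all $M\ge m$. By monotone convergence, the first term bounds the measure of these $x$.

Every remaining $x$ lies in $S_m-X[q,q+1]$ for some bad pair. Choose a maximal disjoint family of boxes $z+Q_{r_m}$ with $z\in S_m$. They lie in $N_m$, so by (4.2) there are at most $2s_0c\,r_m^{-3/2}$ of them. By maximality, the corresponding boxes $z+Q$ cover $S_m$. Summing over the bad pairs gives the second term. ∎

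Combine the two lemmas with Proposition 3.2 and the ergodic theorem. For all integers $T$ beyond a random time that does not depend on $O$,
$$V_T(O)\le\frac{c}{1-e^{-k}}\Big[\frac{T+1+s_0}{1-4\varepsilon}+\varepsilon(T+1)\Big]+2\varepsilon cT.$$
For large $T$ this is at most $(1+C\varepsilon)cT$, with $C$ absolute. Theorem 2.1 is now reduced to Proposition 3.2. ∎

## §5. Proof of Proposition 3.2: Part 1

Fix $\Lambda$, and let $f\in\mathcal F(\Lambda,c)$. We work at a level $L\ge L_1$, where $L_1$ is large and depends only on $\Lambda$. Put
$$\tau=2^{-L},\qquad\delta=\tau^{1/100}.$$
We write $A\lesssim A'$ if $A\le CL^CA'$, with $C$ depending only on $\Lambda$.

For $v\in\mathbb R^d$, let $\mathbb P^v$ be the law of the Brownian bridge from $0$ to $v$ on $[0,\tau]$. Define
$$a(v)=1+\frac{|v|^2}\tau,\qquad h(y,v)=\mathbb E^v\Big[1-\exp\Big(-\int_0^\tau f(y+X(t))\,dt\Big)\Big].$$
In this section we approximate $h$ by a step function, with an error proportional to $c$.

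**Lemma 5.1.** *If $J\subset[0,\tau]$ is an interval with $|J|\ge\tau^2$, then*
$$\|W_J(f)\|_{L^2(\mathbb P^v)}\lesssim a(v)\,c\,|J|.$$

**Proof.** We begin with the moment argument of Kac and Khas'minskii. The process $W_t$ is continuous, increasing and adapted, so
$$W_t^p=p\int_0^t(W_t-W_s)^{p-1}\,dW_s.$$
Also $W_t-W_s\le W_{[s,t]}$, which is independent of the past at time $s$ and has the law of $W_{t-s}$. Induction gives $\mathbb EW_t^p\le p!\,(\mathbb EW_t)^p$ for integers $p\ge1$. By (3.2), $\mathbb EW_t\lesssim ct$ for $\tau^2\le t\le\tau$.

By subadditivity we may assume that $t=|J|\le\tau/2$. The bridge has stationary increments, so we may take $J=[0,t]$. On this interval the density of $\mathbb P^v$ with respect to $\mathbb P$ is at most $2^{d/2}e^{|v|^2/2\tau}\le e^{2a(v)}$. With $p=2\lceil a(v)\rceil$,
$$\|W_t\|_{L^2(\mathbb P^v)}\le\big(e^{2a(v)}\,p!\big)^{1/p}\,\mathbb EW_t\le4e\,a(v)\,\mathbb EW_t.\qquad∎$$

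**Lemma 5.2.** *Suppose that $|v|,|v'|\le2L\sqrt\tau$, that $|v-v'|\le2\delta\sqrt\tau$, and that $z\in D_\tau[-\delta,\delta]^n$. Then*
$$\int|h(y+z,v')-h(y,v)|\,dy\lesssim\delta^{1/4}c\tau.$$

**Proof.** In case (G), write $z=(r,\zeta)$. In case (S), put $r=0$ and $\zeta=z$. Let $\eta=\delta^{1/2}$ and $J=[\eta\tau,(1-\eta)\tau]$. Let $\nu$ be the law of $(B(t))_{t\in J}$ under $\mathbb P^v$, and let $\nu'$ be the law of $(\zeta+B(t-r))_{t\in J}$ under $\mathbb P^{v'}$.

Restrict the time integral in $h(y,v)$ to $J$, and the one in $h(y+z,v')$ to $J-r$. The discarded intervals have lengths between $\eta\tau/2$ and $2\eta\tau$. By Lemma 5.1, this changes each function by $\lesssim\eta c\tau$ in $L^1(dy)$.

The two restricted functions are integrals of the same nonnegative path functional against $\nu$ and $\nu'$. The $dy$-integral of that functional is $W_J$. So their $L^1(dy)$ distance is at most
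$$\int W_J\,d|\nu-\nu'|\le\Big(\int W_J^2\,d(\nu+\nu')\Big)^{1/2}\|\nu-\nu'\|^{1/2}\lesssim c\tau\,\|\nu-\nu'\|^{1/2},$$
where $\|\cdot\|$ denotes total variation.

Given the values at the two endpoints of $J$, both $\nu$ and $\nu'$ are the same Brownian bridge law. It therefore suffices to compare the endpoint laws, which are Gaussian on $\mathbb R^{2d}$. Under $\nu$ the covariance has eigenvalues $\eta\tau$ and $\eta(1-2\eta)\tau$. The two means differ by $\lesssim\delta\sqrt\tau$, and the two covariances by $O(\delta\tau)$. Pinsker's inequality gives
$$\|\nu-\nu'\|\lesssim\delta\eta^{-1/2}+\delta\eta^{-1}\lesssim\delta^{1/2}.\qquad∎$$

Partition $\mathbb R^n$ into translates of $D_\tau[0,\delta)^n$, called *cells*. Each has volume $\kappa=\delta^n\tau^{3/2}$. Partition $\mathbb R^d$ into cubes of side $\delta\sqrt\tau$.

A *site* is the product of a cell that meets $[-\Lambda-1,\Lambda+1]^n$ and a cube that meets $\{|v|\le L\sqrt\tau\}$. There are $\lesssim\delta^{-3}$ such cubes, and at most $2^{CL}$ sites. Let $\bar h$ equal the average of $h$ on each site, and let it vanish off the sites.

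**Lemma 5.3.** *For every $v\in\mathbb R^d$,*
$$\int\bar h(y,v)\,dy\lesssim c\tau,\qquad \int|h-\bar h|(y,v)\,dy\lesssim c\tau\Big(\delta^{1/4}+a(v)\mathbf 1\{|v|>L\sqrt\tau\}\Big).$$

**Proof.** We have $\int h(y,v)\,dy=\mathbb E^vW_\tau$. So Lemma 5.1 gives the first bound, and also the second when $|v|>L\sqrt\tau$.

Let $|v|\le L\sqrt\tau$. On the sites, the second bound follows by averaging Lemma 5.2 over $z$ and $v'$. Off the sites, $y+X$ can reach the support of $f$ only if $X$ leaves $Q$. This part of the integral is at most
$$\|W_\tau\|_{L^2(\mathbb P^v)}\,\mathbb P^v(X\text{ leaves }Q)^{1/2}\lesssim c\tau\,e^{-1/(C\tau)}.\qquad∎$$

## §6. Proof of Proposition 3.2: Part 2

We now replace $\bar h$ by the indicator of a small set of sites. Put $t_i=i\tau$ and $v_i=B(t_{i+1})-B(t_i)$. For an integer $T$ and a Borel function $g:\mathbb R^n\times\mathbb R^d\to[0,1]$, define
$$\Phi_{L,T}(g)=\int\Big[1-\prod_{0\le i<T/\tau}\big(1-g(x+X(t_i),v_i)\big)\Big]dx.$$
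Deleting the $i$th factor decreases this by at most $\int g(y,v_i)\,dy$. Similarly,
$$|\Phi_{L,T}(g)-\Phi_{L,T}(g')|\le\sum_{i<T/\tau}\int|g-g'|(y,v_i)\,dy.\tag{6.1}$$

Set $F_{L,T}=\Phi_{L,T}(h)$. This is the average of $W_T(f)$ over independent Brownian bridges joining the values $B(t_i)$. In particular, $\mathbb EF_{L,T}=\mathbb EW_T(f)$.

Given the values $B(t_i)$ with $i$ even, those with $i$ odd are independent Gaussians. Let $\mathcal A_L$ denote integration over the latter. Then, for *every* continuous path and *every* soft obstacle $f$,
$$\mathcal A_LF_{L,T}=F_{L-1,T},\qquad\lim_{L\to\infty}F_{L,T}=W_T(f).\tag{6.2}$$
The first identity is the midpoint construction of the bridge. For the second, the interpolating paths converge uniformly in probability to the given path. Moreover, $W_T(f)$ is a bounded continuous function of the path, because translation is continuous in $L^1$. Thus (6.2) involves no null set depending on $f$.

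On an auxiliary probability space, with expectation $\mathbf E$, choose a random set $\Sigma$ of sites. Include the sites independently, each with probability equal to the value of $\bar h$ on it. The law of $\Sigma$ is determined by $f$ and $L$. Write $|\Sigma|$ for the number of chosen sites and $\mathbf 1_\Sigma$ for the indicator of their union. By Lemma 5.3,
$$\kappa\,\mathbf E|\Sigma|\lesssim\delta^{-3}c\tau.\tag{6.3}$$
Since $c\le\Lambda$, this gives $\mathbf E|\Sigma|\lesssim\delta^{-6}\tau^{-1/2}$. So, for $L_1$ large,
$$\mathbf E|\Sigma|\le\tau^{-3/5}.\tag{6.4}$$

Call an index $i$ *repeated* if $X(t_j)-X(t_i)\in D_\tau[-\delta,\delta]^n$ for some $j>i$. In case (G) no index is repeated. In case (S) an index is repeated with probability at most $C\delta^3\sum_{j\ge1}j^{-3/2}$. For integers $q\ge0$, put
$$\xi_{L,q}=\tau\sum_{i:\ q\le t_i<q+1}\Big(\delta^{1/4}+a(v_i)\mathbf 1\{|v_i|>L\sqrt\tau\}+\mathbf 1\{i\text{ is repeated}\}\Big).$$
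These variables do not depend on $f$ or $c$, and
$$\mathbb E\xi_{L,q}\le C2^{-L/400}.\tag{6.5}$$

**Lemma 6.1.** *For every path,*
$$\big|F_{L,T}-\mathbf E\,\Phi_{L,T}(\mathbf 1_\Sigma)\big|\lesssim c\sum_{q<T}\xi_{L,q}.$$

**Proof.** By (6.1) and Lemma 5.3, replacing $h$ by $\bar h$ costs no more than the stated bound.

Next delete the repeated factors from both $\Phi_{L,T}(\bar h)$ and $\mathbf E\Phi_{L,T}(\mathbf 1_\Sigma)$. Each deletion costs at most $\int\bar h(y,v_i)\,dy\lesssim c\tau$.

For each $x$, the remaining points $x+X(t_i)$ lie in distinct cells. So the variables $\mathbf 1_\Sigma(x+X(t_i),v_i)$ are independent on the auxiliary space, with means $\bar h(x+X(t_i),v_i)$. The two remaining expressions are therefore equal. ∎

## §7. Proof of Proposition 3.2: Part 3

For a deterministic set $\Sigma$ of level-$L$ sites, write
$$\Delta_{L,T}(\Sigma)=\Phi_{L,T}(\mathbf 1_\Sigma)-\mathcal A_L\Phi_{L,T}(\mathbf 1_\Sigma).$$
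By (6.1) with $g'=0$, we always have $|\Delta_{L,T}(\Sigma)|\le T\kappa|\Sigma|/\tau$. For small sets this improves uniformly.

**Lemma 7.1.** *There is an a.s. finite random variable $T_2$ such that*
$$|\Delta_{L,T}(\Sigma)|\le\tau^{1/10}\,T\kappa|\Sigma|/\tau$$
*for all integers $T\ge T_2$, all $L\ge L_1$, and all sets $\Sigma$ of at most $\tau^{-3/4}$ sites.*

**Proof.** Fix a nonempty $\Sigma$ and condition on the even grid values. Then $\Phi_{L,T}(\mathbf 1_\Sigma)$ is a function of $T/(2\tau)$ independent midpoints. Each midpoint enters only two factors, so changing it changes the function by at most $2\kappa|\Sigma|$.

The bounded differences inequality [12] says that a function of $N$ independent variables, with differences at most $b$, deviates from its mean by more than $x$ with probability at most $2e^{-2x^2/(Nb^2)}$. So the asserted bound fails with probability at most $2\exp(-T\tau^{-4/5})$.

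There are at most $\exp(CL\tau^{-3/4})$ admissible sets $\Sigma$, and
$$\sum_{L\ge L_1}\sum_{T\ge1}\exp\big(CL\,2^{3L/4}-T\,2^{4L/5}\big)<\infty.$$
By the Borel–Cantelli lemma, a.s. only finitely many pairs $(L,T)$ are exceptional. ∎

Let $T\ge T_2$, and return to the random set $\Sigma$ associated with an arbitrary $f\in\mathcal F(\Lambda,c)$. Use Lemma 7.1 when $|\Sigma|\le\tau^{-3/4}$, and the trivial bound otherwise. Since $\mathbf E[|\Sigma|^2]\le\mathbf E|\Sigma|\,(1+\mathbf E|\Sigma|)$, the estimates (6.3) and (6.4) give
$$\mathbf E|\Delta_{L,T}(\Sigma)|\le\frac{T\kappa}\tau\Big(\tau^{1/10}\,\mathbf E|\Sigma|+\tau^{3/4}\,\mathbf E[|\Sigma|^2]\Big)\lesssim cT\tau^{7/100}.$$
Lemma 6.1 holds for every path, so we may apply $\mathcal A_L$ to it. With (6.2), we find
$$|F_{L,T}-F_{L-1,T}|\le c\sum_{q<T}CL^C\big(2^{-7L/100}+\xi_{L,q}+\mathcal A_L\xi_{L,q}\big).$$
Sum over $L>L_0$, where $L_0\ge L_1$, and use the limit in (6.2). This gives
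$$|W_T(f)-F_{L_0,T}|\le c\sum_{q<T}\Xi_q,\qquad \Xi_q=\sum_{L>L_0}CL^C\big(2^{-7L/100}+\xi_{L,q}+\mathcal A_L\xi_{L,q}\big).\tag{7.1}$$

It remains to treat the single level $L_0$. Let $G_T$ be the maximum of
$$\big|\Phi_{L_0,T}(\mathbf 1_\Sigma)-\mathbb E\Phi_{L_0,T}(\mathbf 1_\Sigma)\big|$$
over the finitely many sets $\Sigma$ of level-$L_0$ sites. For each of these sets, the functional is nonnegative, integrable and subadditive over blocks of time. Kingman's subadditive ergodic theorem therefore gives $G_T/T\to0$ a.s.

The displayed difference vanishes when $\Sigma$ is empty. By (6.3), the random set $\Sigma$ is nonempty with probability at most $C(L_0)c$. Lemma 6.1 and its expectation now give
$$|F_{L_0,T}-\mathbb EW_T(f)|\le C(L_0)\,c\,G_T+c\sum_{q<T}CL_0^C\big(\xi_{L_0,q}+\mathbb E\xi_{L_0,q}\big).\tag{7.2}$$

Add (7.1) and (7.2), and divide by $cT$. The resulting upper bound is a random variable that depends on neither $f$ nor $c$. Each summand is a fixed integrable function of $B(q+\cdot)-B(q)$. By the ergodic theorem and (6.5), the bound converges a.s. to a constant no larger than
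$$C\sum_{L\ge L_0}L^C2^{-L/400}.$$
Choose $L_0$ so that this is less than $\varepsilon$. This proves Proposition 3.2, and with it Theorem 2.1. ∎

## §8. Epilogue

**8.1.** Theorem 1.1 has a planar consequence. If $B'$ is planar Brownian motion, then a.s., for all compact $K\subset\mathbb R^2$, the set $B'[0,1]+K$ has positive area if and only if $K$ has positive logarithmic capacity. To see this, add a third Brownian coordinate and consider $K\times[0,R]$, with $R$ larger than the oscillation of that coordinate on $[0,1]$. The spatial sum has positive volume exactly when the planar sum has positive area. The cylinder has positive Newtonian capacity exactly when $K$ has positive logarithmic capacity.

**8.2.** The restriction on the dimension comes from (6.4) and Lemma 7.1. For Brownian motion in $\mathbb R^d$, about $\tau^{1-d/2}$ sites are chosen, against $\tau^{-1}$ independent midpoints. The count succeeds precisely when $d<4$, which is also the range in which the path has double points. For the graph it succeeds only when $d=1$. We do not know whether Theorem 1.1 holds for $d\ge4$ with $\mathrm{Cap}_{d-2}$, or whether Corollary 2.3 holds for $d=2,3$ with $\mathrm{Cap}_{d/2}$. The missing estimate resembles the Gaussian width problems studied in [3].

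**8.3.** Does Corollary 2.3 hold for the Brownian sheet? The product formula of §6 uses the conditional independence of the bridges, and the sheet has no direct counterpart of it. The present argument does not decide this question.
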